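\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{MAINtheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\e{{\rm e}}
\newcommand\dd{\,{\rm d}}
\newcommand\Ra{{\rm Ra}}
\newcommand\Pm{{\rm Pm}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\nab}{\nabla_{\!\eps}}
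\newcommand{\Bb}{\overline{B}}

\begin{document}
\title{Layered alpha-effects and the strong-field dynamo problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that thermal convection in a rapidly rotating layer can sustain a magnetic field whose strength does not vanish with the Ekman number $E$. The setting is the full Boussinesq magnetohydrodynamic system between no-slip, isothermal and electrically insulating plates, with no imposed field or force. For any fixed Prandtl numbers and all Rayleigh numbers with $E^{-1}\lesssim\Ra\lesssim E^{-4/3}$, we construct smooth steady solutions with Elsasser number comparable to $(E\,\Ra)^{-1}$. The state of rest is spectrally stable in this range, so these dynamos are subcritical, by a factor as large as $E^{-1/3}$. Letting $E\to0$ gives a self-excited magnetostrophic dynamo satisfying Taylor's constraint. The solutions consist of two families of small-scale convection rolls, trapped at different heights. The alpha-effect of each family generates the component of the field that allows the other one to convect.
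\end{abstract}

\maketitle
\tableofcontents

\section{The strong-field dynamo problem}

The magnetic field of the Earth is believed to be maintained by convection in its rapidly rotating liquid core. The standard local model of this process, introduced by Childress and Soward \cite{CS72}, is a conducting layer heated from below and rotating about the vertical axis. On $\Omega=(\RR/\ell\ZZ)^2\times(-1,1)$, the velocity $u$, the deviation $\Theta$ from the linear temperature profile and the magnetic field $B$ solve the \emph{convective dynamo equations}
\begin{equation}\label{CDE}\tag{CDE}
\begin{cases}
\frac{E}{\Pm}(\partial_tu+u\cdot\nabla u)+e_3\times u+\nabla p=E\Delta u+(\nabla\times B)\times B+qE\,\Ra\,\Theta e_3,\\
\partial_t\Theta+u\cdot\nabla\Theta=u_3+q\Delta\Theta,\\
\partial_tB=\nabla\times(u\times B)+\Delta B,\\
\nabla\cdot u=\nabla\cdot B=0 .
\end{cases}
\end{equation}
Here $E$, $\Ra$ and $\Pm$ are the Ekman, Rayleigh and magnetic Prandtl numbers, and $q$ is the ratio of thermal to magnetic diffusivity. In these units $|B|^2$ is the Elsasser number. The plates are rigid, isothermal and insulating:
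\begin{equation}\label{eq:BC}
\begin{gathered}
u=0,\quad\Theta=0\quad\text{on }\{z=\pm1\},\\
B\text{ extends continuously to }\{|z|\ge1\},\text{ with }\nabla\times B=0,\ \nabla\cdot B=0,\ \lim_{|z|\to\infty}B=0 .
\end{gathered}
\end{equation}
In particular, buoyancy is the only source of energy.

Rapid rotation inhibits convection: the state of rest only loses stability at $\Ra\sim E^{-4/3}$. An \emph{imposed} magnetic field of size one lowers this threshold to $\Ra\sim E^{-1}$, see \cite{Ch61,ER70}. This led to the expectation, which goes back to \cite{CS72,R78}, that \eqref{CDE} has a \emph{strong-field branch}, on which the flow itself generates the field that makes it possible. We formulate the question as follows. For fixed $q,\Pm,\ell$, are there solutions with
\[
\limsup_{E\to0}E\,\Ra<\infty,\qquad \liminf_{E\to0}\ \inf_{t\ge0}\|B(t)\|_{L^2(\Omega)}>0\,?
\]
We show that there are, and that they can be taken steady.

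\begin{MAINtheorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $E,q,\Pm,\ell>0$ and
\begin{equation}\label{eq:range}
C_0\,(1+q^{-2}+\ell^{-1})\,E^{-1}\le\Ra\le C_0^{-1}\min\{1,\Pm^{8/3}\}\,E^{-4/3}.
\end{equation}
Then \eqref{CDE}--\eqref{eq:BC} has a smooth steady solution such that
\begin{equation}\label{eq:sizes}
C_0^{-1}\le E\,\Ra\,\|B\|_{L^r(\Omega)}^2\le C_0,\qquad C_0^{-1}\le\frac{\|u\|_{L^r(\Omega)}^2}{E\,\Ra}\le C_0,\qquad 2\le r\le\infty,
\end{equation}
where $\Omega$ carries the normalized Lebesgue measure.
\end{MAINtheorem}

Fix $q,\Pm,\ell$ and a large value of $E\,\Ra$. Then \eqref{eq:range} holds for all small $E$, and the field stays bounded below. The magnetic energy exceeds the kinetic energy $\frac E{\Pm}\|u\|_{L^2}^2$ by a factor of order $E^{-1}$. The Rayleigh number is $O(E^{1/3})$ times the linear threshold, for which we give a short proof of the classical lower bound in Appendix \ref{appendix}. Since the estimates are uniform in $E$, viscosity and inertia can be removed altogether.

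\begin{corollary}[A self-excited Taylor state]\label{cor:Taylor}
For every $R\ge C_0(1+q^{-2}+\ell^{-1})$, the magnetostrophic system
\[
e_3\times u+\nabla p=(\nabla\times B)\times B+qR\,\Theta e_3,\qquad u\cdot\nabla\Theta=u_3+q\Delta\Theta,\qquad\nabla\times(u\times B)+\Delta B=0
\]
has a weak solution with $u,B$ divergence-free, $u,B,\nabla\times B\in L^\infty$, $\Theta,B\in H^1$ and $B\ne0$. It satisfies \eqref{eq:BC} with $u=0$ replaced by $u_3=0$, as well as Taylor's constraint $\int_{-1}^1e_3\cdot\nabla\times((\nabla\times B)\times B)\dd z=0$.
\end{corollary}

These are existence results. We make no claim about the stability of the solutions, and we do not prove that dynamo action is impossible for $\Ra\ll E^{-1}$.

\subsection{Kinematic, weak-field and strong-field dynamos}
Most of the rigorous theory is kinematic, meaning that the velocity is chosen freely. It starts with the examples of Backus \cite{B58} and Herzenberg \cite{H58}, and includes the periodic dynamos of G.O. Roberts \cite{R70}. Coti Zelati, Sorella and Villringer used the alpha-effect to construct a fast dynamo on $\RR^3$ in \cite{CZSV25}, and later settled the fast dynamo conjecture on $\TT^3$ in \cite{CZSV26a,CZSV26b}. For the magnetohydrodynamic equations with a prescribed force, the alpha-effect is known to produce instabilities \cite{GV05,B11}. In \eqref{CDE} neither the velocity nor the force is at our disposal.

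For the convective problem, Childress and Soward \cite{CS72} and Soward \cite{S74} developed a formal theory of \emph{weak-field} dynamos near the linear threshold, with $|B|^2\sim E$. Fautrelle and Childress \cite{FC82} extended it to larger fields, and \cite{CJTA15} gives a fully nonlinear multiscale model. The evidence for strong-field and subcritical dynamos is numerical \cite{SP93,JR00,RJ02,HC16,CBG20}. The limit $E=0$ and its constraint are due to Taylor \cite{T63}. Rigorous work on inertialess models includes the linearized analysis of \cite{GGV17} and the a priori bounds of \cite{AG26}. As far as we know, it had not been proved for any value of the parameters that \eqref{CDE} has a solution whose magnetic field does not decay.

\subsection{The layered alpha-effect}\label{sub:alpha}
We take two ideas from \cite{CZSV25}. The first, which originates in \cite{SKR66,R70}, is that a small-scale flow with small local magnetic Reynolds number acts on a large-scale field through an explicit \emph{alpha-matrix}. For the ABC flows of \cite{CZSV25}, this matrix is a sum of rank-one terms, one for each helical wave, and two of them are needed for dynamo action. The second idea is to place building blocks so far apart that they can be analyzed one at a time. Here the blocks will be the two rank-one terms.

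Consider a mean field $\Bb=(X(z),Y(z),0)$ and two families of thin rolls,
\[
u=(0,\zeta_1\sin x,w_1\cos x)+(-\zeta_2\sin y,0,w_2\cos y),
\]
written in the rescaled variables of Section \ref{sub:scaling}, with the lower plate at $z=0$ and the midplane at $z=L$. To leading order the rolls induce the field $b=\Bb\cdot\nabla u$, and the horizontal average of $u\times b$ is $-{\rm diag}(w_1\zeta_1,w_2\zeta_2,0)\Bb$. The Lorentz force acts on the two families as a friction, with coefficients $X^2$ and $Y^2$. When this friction dominates viscosity, a two-scale expansion of the kind used in \cite{CS72,FC82} gives
\begin{equation}\label{eq:reduced}
\begin{aligned}
w_1'&=X^2\zeta_1,&\qquad\zeta_1'&=(X^2-1)w_1,&\qquad X'&=a_1-w_2\zeta_2Y,\\
w_2'&=Y^2\zeta_2,&\zeta_2'&=(Y^2-1)w_2,&Y'&=a_2+w_1\zeta_1X,
\end{aligned}
\end{equation}
with constants $a_1,a_2$. We look for fields that are odd about the midplane, so that $X$ and $Y$ vanish at both $z=0$ and $z=L$.

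For large $L$, our solution has $X\approx a_1(z-L)$ and $Y\approx a_2z$ in the bulk. Each family of rolls is trapped near the zero of its own field component, as resistive interchange modes are \cite{FKR63}. The first family sits at the midplane, and its alpha-effect brings $Y$ back to zero there. The second sits at the plate, and does the same for $X$. This requires the integrals of $w_1\zeta_1X$ and $w_2\zeta_2Y$ to have opposite signs, and Lemma \ref{lem:half} shows that they do. The use of two distant cells that feed each other recalls \cite{H58}.

\subsection{Notation}
We write $\TT=\RR/2\pi\ZZ$ and $w=u_3$. The horizontal part of a vector $v$ is $v_h$. The horizontal average of $f$ is $\overline f$, and its horizontal Fourier coefficients are $f_\xi(z)$, $\xi\in\ZZ^2$. A norm or scalar product without subscript is that of $L^2$.

\subsection{Strategy of the proof}
The proof is a fixed point argument for the mean field, the amplitudes of the rolls and the small-scale fields.

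\medskip
\emph{The mean field.} In Section \ref{sec:mean} we describe a convex set of mean fields that is preserved by the limit problem \eqref{eq:reduced}. For each field in this set, magnetic friction beats buoyancy on every mode except the two chosen ones.

\medskip
\emph{Estimates without viscosity.} Magnetic friction is degenerate, and as $E\to0$ we control one horizontal derivative fewer on the velocity than on the current. For this reason we freeze the \emph{whole} magnetic field in Ohm's law and in the Lorentz force. The top-order terms then cancel in the energy identity, and the commutators can afford the loss. This is done in Section \ref{sec:estimates}, which also deals with the Ekman layers.

\medskip
\emph{Closing the loop.} In Section \ref{sec:proof} we adjust the slopes $a_i$ so that the rolls are neutral, and their amplitudes so that they regenerate the mean field.

\section{Trapped modes and the mean field}\label{sec:mean}
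For a continuous real function $\beta$ on an interval, let
\[
Q_\beta(w)=\int|f|^2+\beta^2|w|^2,\qquad w'=\beta f,
\]
where $f\in L^2$ is taken to be zero on $\{\beta=0\}$. An endpoint is called \emph{Dirichlet} if we impose $w=0$ there, and \emph{free} if we impose nothing. On a bounded interval, and on $(0,\infty)$ when $\beta$ is linear, the form domain embeds compactly in $L^2$. The eigenfunctions are the solutions of
\begin{equation}\label{eq:ode}
w'=\beta^2\zeta,\qquad\zeta'=(\beta^2-\lambda)w,
\end{equation}
with $w=0$ at a Dirichlet endpoint and $\zeta=0$ at a free one. Here $f=\beta\zeta$. In particular all eigenvalues are simple. Ground states are normalized by $w\ge0$ and $\|w\|=1$.

\subsection{The two building blocks}
Let $\beta(t)=at$ on $(0,\infty)$, with $a>0$. We speak of \emph{type $1$} if the origin is free, and of \emph{type $2$} if it is Dirichlet. Rescaling $t$ by $a^{2/3}$ shows that the lowest eigenvalue of type $i$ equals $(a/a_i^\star)^{2/3}$ for some $a_i^\star>0$. For the ground state with $a=a_i^\star$, set
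\[
m_i^\star=\int_0^\infty w\zeta\beta,\qquad G_i^\star(t)=\frac1{m_i^\star}\int_0^tw\zeta\beta .
\]

\begin{lemma}\label{lem:half}
We have $m_1^\star<0<m_2^\star$ and $G_i^\star(t)>0$ for $t>0$. Moreover $a_1^\star>1$ and $a_2^\star>1/10$.
\end{lemma}

\begin{proof}
By uniqueness for \eqref{eq:ode}, $w>0$ on $(0,\infty)$. For type $1$, the function $\zeta$ starts from zero, decreases until $\beta=1$, and increases afterwards. If it returned to zero, $w$ would increase from then on, which is impossible in $L^2$. Hence $w\zeta\beta<0$ on $(0,\infty)$. For type $2$ we have $w=O(t^3)$ at the origin, and
\[
\int_0^tw\zeta\beta=\int_0^t\frac{(w^2)'}{2ar}\dd r=\frac{w(t)^2}{2at}+\int_0^t\frac{w^2}{2ar^2}\dd r>0 .
\]
For the last claim take $a=1$ and $r=t^3/3$, so that $Q_\beta(w)=\int(w_r^2+w^2)\dd r$. Let $\gamma=(3/2)^{1/3}\Gamma(4/3)=1.02\ldots$ The function $\e^{-r}$ has $Q_\beta=1$ and $\int w^2\dd t=\gamma$. The function $r\e^{-r}$ has $Q_\beta=1/2$ and $\int w^2\dd t=\gamma/9$. Therefore $(a_1^\star)^{-2/3}<1$ and $(a_2^\star)^{-2/3}<9/2<10^{2/3}$.
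\end{proof}

\subsection{The admissible mean fields}
Given $\sigma_1,\sigma_2,L>0$, let $\cA$ be the convex set of $(a_1,a_2,G_1,G_2)\in\RR^2\times C([0,L])^2$ with
\[
|a_i-a_i^\star|\le\sigma_1,\qquad|G_i(t)-G_i^\star(t)|\le\sigma_2\e^{-t},\qquad G_i(0)=0,\quad G_i(L)=1 .
\]
To each element of $\cA$ we associate the field $\Bb=(X,Y,0)$ given by
\begin{equation}\label{eq:XY}
X(z)=a_1\big(z-LG_2(z)\big),\qquad Y(z)=a_2\big(z-L+LG_1(L-z)\big),
\end{equation}
which vanishes at $z=0$ and $z=L$. Let $(\lambda_1,w_1,\zeta_1)$ and $(\lambda_2,w_2,\zeta_2)$ be the ground states of $Q_X$ and $Q_Y$ on $(0,L)$, with $0$ Dirichlet and $L$ free. They depend continuously on the element of $\cA$. Set
\[
g_1(t)=(w_1\zeta_1X)(L-t),\quad g_2(t)=(w_2\zeta_2Y)(t),\quad m_i=\int_0^Lg_i,\quad G_i^0(t)=\frac1{m_i}\int_0^tg_i .
\]
Finally, let $\Pi_\xi$ be the orthogonal projection onto $w_1$ if $\xi=(\pm1,0)$, onto $w_2$ if $\xi=(0,\pm1)$, and zero otherwise.

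\begin{MAINtheorem}\label{thm:mean}
There are $\sigma_1,\sigma_2,L,c_0>0$ such that $\cA\ne\emptyset$ and the following holds on $\cA$.
\begin{enumerate}
\item[(i)] We have $a_i>1/10$, $\frac12\le\lambda_i\le2$, $(-1)^im_i\ge c_0$, and
\[
|a_i\lambda_i^{-3/2}-a_i^\star|\le\frac{\sigma_1}2,\qquad|G_i^0(t)-G_i^\star(t)|\le\frac{\sigma_2}2\e^{-t}.
\]
\item[(ii)] Let $\xi\in\ZZ^2\setminus\{0\}$, and let $w\ne0$ satisfy $w'=|\xi|^{-1}(\xi\cdot\Bb)f$ on $(0,L)$ with $f\in L^2$. Suppose that $w(0)=0$, and that also $w(L)=0$ if $\xi_1+\xi_2$ is even. Then
\begin{equation}\label{eq:gap}
\|f\|^2+\|(\xi\cdot\Bb)w\|^2>\|(1-\Pi_\xi)w\|^2 .
\end{equation}
\item[(iii)] The functions $X$ and $Y$ are linearly independent.
\end{enumerate}
\end{MAINtheorem}

\begin{proof}
Let $\tau=10^{-3}$, $T=40$ and $\sigma_2=\frac12\min_i\inf_{t\ge\tau}G_i^\star(t)$, which is positive by Lemma \ref{lem:half}. We choose $\sigma_1$ small, in particular so that $a_1>1$ and $a_2>1/10$, and then $L$ large.

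\medskip
\emph{Step 1: localization.} Put $\beta_1(t)=-X(L-t)$ and $\beta_2(t)=Y(t)$, so that
\[
\beta_i(t)=a_i\big(LG_{3-i}(L-t)-(L-t)\big).
\]
In the variable $t$, the $i$-th eigenvalue problem has type $i$ at the origin, and $g_i=w\zeta\beta_i$. Since $G_{3-i}(r)\ge\sigma_2$ for $r\ge\tau$, and $G_{3-i}(r)\ge3/4$ for large $r$, we have
\begin{equation}\label{eq:beta}
\beta_i\ge cL\ \text{ on }[L/2,L-\tau],\qquad\beta_i(t)=a_it+O(L\e^{-(L-t)}).
\end{equation}
The second statement uses $|1-G^\star_i(t)|\lesssim\e^{-10t}$, which follows from the argument below applied on the half-line. In particular $\beta_i^2\ge10$ on $[T,L-\tau]$.

Write $\beta=\beta_i$, and let $Q^t$ be the part of $Q_\beta(w)$ coming from $(t,L)$. Since $|(|w|^2)'|\le|f|^2+\beta^2|w|^2$, we have $\sup_{[L-1,L]}|w|^2\le2Q^{L-1}$. Hence every $w$ satisfies
\begin{equation}\label{eq:tail}
\int_t^L|w|^2\le\Big(\frac1{10}+2\tau\Big)Q^t\le\frac18Q^t,\qquad T\le t\le L-1 .
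\end{equation}
Now let $w$ be a real normalized eigenfunction with $\lambda\le2$, and $M=-w\zeta$. Then $M(L)=0$ and $-M'=\beta^2\zeta^2+(\beta^2-\lambda)w^2$. On $[T,L-1]$ this gives $\frac34Q^t\le M(t)\le Q^t$ and $-M'\ge10M$. As $|w\zeta\beta|=|wf|$, we obtain, uniformly in $L$,
\begin{equation}\label{eq:agmon}
\int_t^L\big(w^2+|w\zeta\beta|\big)\lesssim\e^{-10t},\qquad0\le t\le L .
\end{equation}

\medskip
\emph{Step 2: proof of (i).} Let $L\to\infty$ along a sequence on which $a_i\to a$. By \eqref{eq:ode}, \eqref{eq:beta} and \eqref{eq:agmon}, normalized eigenfunctions with $\lambda\le2$ have subsequences converging to eigenfunctions of the half-line problem. The convergence of $(w,\zeta)$ is locally uniform, and that of $w$ also holds in $L^2$.

Conversely, the half-line ground state can be approximated by functions $-\int_t^\infty arf(r)\dd r$ with $f$ compactly supported. Replacing $ar$ by $\beta_i(r)$ gives test functions on $(0,L)$, after an $o(1)$ change of $f$ that restores the Dirichlet condition when $i=2$. Thus the ground states converge. Uniformly on $\cA$, we get
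\[
\lambda_i-(a_i/a_i^\star)^{2/3}\to0,\qquad\sup_t\e^t\big|G_i^0(t)-G_i^\star\big((a_i/a_i^\star)^{2/3}t\big)\big|\to0,
\]
and $m_i$ approaches its half-line value. For small $\sigma_1$ and large $L$ this proves (i). Orthogonality passes to the limit, so it also shows that the second eigenvalues of $Q_X$ and $Q_Y$ exceed $1$. The choice $a_i=a_i^\star$, $G_i=G_i^\star/G_i^\star(L)$ shows that $\cA\neq\emptyset$.

\medskip
\emph{Step 3: proof of (ii) when $\xi_1\xi_2=0$.} For $|\xi|=1$, \eqref{eq:gap} follows from $\lambda_i>0$ and the bound on the second eigenvalue. For $|\xi|\ge2$ and $\|w\|=1$, the left-hand side is at least $Q_\beta(w)+3\|\beta w\|^2$, in the variable $t$. We may assume that $Q_\beta(w)\le2$. By \eqref{eq:tail}, and because $w$ vanishes at one endpoint,
\[
\frac3{4T}\le\sup|w|^2\le2\sqrt2\,\|\beta w\| .
\]
So the left-hand side exceeds $\lambda_i$ by an absolute constant. It exceeds $1$ if $\sigma_1$ is small and $L$ is large.

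\medskip
\emph{Step 4: the remaining modes.} On $I=[L^{1/4},L-L^{1/4}]$, \eqref{eq:beta} gives $X=a_1(z-L)+o(1)$ and $Y=a_2z+o(1)$. This proves (iii). Let now $\xi_1\xi_2\ne0$, $\beta=\xi\cdot\Bb$ and $\mu=\int_0^L(1-\beta^2/2)_+$. We have
\[
\|w\|^2\le\tfrac12\|\beta w\|^2+\mu\sup|w|^2,\qquad\|f\|^2+\tfrac12\|\beta w\|^2\ge\frac{|\xi|}{\sqrt2}\int_0^L\big|(|w|^2)'\big| .
\]
It therefore suffices to show that $\mu<|\xi|/\sqrt2$. If $\xi=\pm(1,1)$, then $w$ vanishes at both endpoints and $\mu<2$ suffices.

If $\xi_1\xi_2<0$, then $|\beta|\gtrsim L$ on $I$, and $I$ does not contribute to $\mu$. If $\xi_1\xi_2>0$, then $\beta=\pm a(z-z_0+o(1))$ on $I$ for some $z_0$, with $a=|\xi_1|a_1+|\xi_2|a_2$. Thus $I$ contributes at most $\frac{4\sqrt2}{3a}+o(1)$. For $\xi=\pm(1,1)$ we have $a>1.1$, and this is less than $1.72$. Otherwise $a>1.2$ and it is less than $1.572$, whereas $|\xi|/\sqrt2\ge\sqrt{5/2}>1.581$.

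The complement of $I$ contributes at most $2L^{1/4}$, which settles the case $|\xi|>4L^{1/4}$. If $|\xi|\le4L^{1/4}$, then \eqref{eq:beta} gives $|\beta|\ge cL-O(L^{1/2})$ on $[\tau,L-\tau]\setminus I$. The complement of $I$ then contributes at most $2\tau=0.002$, and the proof is complete.
\end{proof}

From now on $\sigma_1,\sigma_2,L,c_0$ are fixed, and all constants may depend on them. We extend $\Bb$ and $\zeta_i$ to $(0,2L)$ as odd functions about $z=L$, and $w_i$ as even ones.

\section{Uniform estimates for the small-scale fields}\label{sec:estimates}

\subsection{Rescaling and symmetries}\label{sub:scaling}
Let $k$ be the largest multiple of $2\pi/\ell$ not exceeding $E\,\Ra/L$, and set
\[
\eps=\delta^2=\frac Lk,\qquad\nu=\frac{Ek^3}L,\qquad\varrho=\frac{E\,\Ra}{kL},\qquad\omega=\delta\Big(1+\frac1q\Big)+|\varrho-1|+\nu^{1/8}\Big(1+\frac1{\Pm}\Big).
\]
Under \eqref{eq:range}, $\omega$ is as small as we wish if $C_0$ is large. We use $(kx,ky,L(z+1))$ as new coordinates, and measure $u$, $B$ and $\Theta$ in units of $k\delta$, $\delta$ and $\delta/(qk\varrho)$. We look for solutions on $\cD=\TT^2\times(0,2L)$, and write $\nab=(\partial_x,\partial_y,\eps\partial_z)$ and $\Delta_\eps=\nab\cdot\nab$.

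Let $\cP$ be the orthogonal projection onto the fields $j$ with $\nab\cdot j=0$, $j_3=0$ on $\partial\cD$ and $\int_\cD j=0$. To obtain a steady solution of \eqref{CDE}--\eqref{eq:BC} it suffices to solve
\begin{align}
&\eps^{-1}(e_3\times u+\nab p)-\nu\Delta_\eps u=j\times B+\theta e_3+f(u),\qquad\nab\cdot u=0,\label{eq:mom}\\
&j=\cP(u\times B),\qquad-\Delta_\eps\theta=w+h(u,\theta),\label{eq:ohm}\\
&\nab\times B=\delta j\,\mathbf 1_{\cD},\qquad\nab\cdot B=0\quad\text{on }\TT^2\times\RR,\label{eq:amp}
\end{align}
with $u=0$ and $\theta=0$ on $\partial\cD$, $\overline\theta=0$, and $B\to0$ at infinity. Here
\[
f(u)=-\frac{\nu\delta}{\Pm}u\cdot\nab u,\qquad h(u,\theta)=(\varrho-1)w-\frac\delta q\big(u\cdot\nab\theta-\overline{u\cdot\nab\theta}\big)-\frac\eps{q^2}wH,
\]
and $H(z)$ is $\overline{w\theta}$ minus its vertical average. The rescaled temperature is $\theta+(q\delta)^{-1}\int_0^zH$, and the buoyancy of the second term is absorbed in the pressure.

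We write $B=\Bb+\delta b$ with $\overline b=0$. On the nonzero modes, \eqref{eq:amp} is solved by the Biot--Savart law
\begin{equation}\label{eq:BS}
b=\nab\times(-\Delta_\eps)^{-1}\big((j-\overline j)\mathbf 1_\cD\big).
\end{equation}

All fields are taken \emph{symmetric} in the following sense. Let $S={\rm diag}(-1,-1,1)$ and $\mathbf x'=(x+\pi,y+\pi,2L-z)$. We require
\[
(u,B,\theta)(S\mathbf x)=(Su,-SB,\theta)(\mathbf x),\qquad(u,B,\theta)(\mathbf x')=(-Su,SB,-\theta)(\mathbf x).
\]
These symmetries are preserved by all the equations below. They imply that $\overline u=0$, that $w$ is even in $(x,y)$, and that $\Bb$ is horizontal and odd about $z=L$. Moreover $w_\xi$ is odd about $z=L$ if $\xi_1+\xi_2$ is even, and even otherwise.

\subsection{Estimates for one horizontal mode}
Fix $\xi\ne0$. Let $e=\xi/|\xi|$ and $e^\perp=e_3\times e$, and denote the components of a vector along $e$ and $e^\perp$ by the subscripts $\parallel$ and $\perp$. With $\varkappa=\eps/|\xi|$, the relation $j=\cP v$ reads
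\[
j_\perp=v_\perp,\qquad(1-\varkappa^2\partial_z^2)j_3=v_3+i\varkappa v_\parallel',\qquad j_3(0)=j_3(2L)=0,\qquad j_\parallel=i\varkappa j_3' .
\]
The Green's function of $1-\varkappa^2\partial_z^2$ shows that $\cP$ is bounded on $L^2(0,2L)$ and on $L^\infty(0,2L)$, uniformly in $\varkappa$. As $\varkappa\to0$, it converges strongly on $L^2$ to the projection that deletes $v_\parallel$. In the same way, \eqref{eq:BS} is uniformly bounded on $L^2$ and $L^\infty$, and converges strongly on $L^2$ to $j\mapsto i\xi\times j/|\xi|^2$. With Dirichlet conditions, $\nab\Delta_\eps^{-1}$ is also uniformly bounded on $L^\infty$.

The next lemma handles the Ekman layers, whose thickness is $d=(\nu\eps^3)^{1/2}$. Let $\cR$ be the inverse of $e_3\times\,\cdot\,+\nu\eps|\xi|^2-d^2\partial_z^2$ on horizontal vectors, with Dirichlet conditions. Since $e_3\times$ has eigenvalues $\pm i$, the kernel of $\cR$ and $d$ times its $z$-derivative are bounded by $Cd^{-1}\e^{-|z-z'|/2d}$. Hence
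\begin{equation}\label{eq:R}
\|\cR v\|\lesssim\|v\|,\qquad\|\cR v\|_{L^\infty}+d\|\partial_z\cR v\|_{L^\infty}\lesssim\min\{\|v\|_{L^\infty},d^{-1/2}\|v\|\}.
\end{equation}
Also, $\cR\to(e_3\times)^{-1}$ strongly on $L^2$ as $d\to0$ and $\nu\eps|\xi|^2\to0$.

\begin{lemma}\label{lem:Ekman}
Let $\eps,\nu\le1$. Suppose that $\eps^{-1}(e_3\times u+\nab p)-\nu\Delta_\eps u=F$ and $\nab\cdot u=0$ on the mode $\xi$, with $u=0$ at $z=0,2L$. Then $u_h=\cR(-i\xi p+\eps F_h)$ and
\begin{align}
\|p\|_{H^1}&\lesssim|\xi|^{-1}\|u\|+\|F\|+\nu|\xi|\|\nab u\|,\label{eq:p}\\
\Big\|\frac w{|\xi|}+i\int_0^zF_\perp\Big\|_{L^\infty}&\lesssim\nu|\xi|\|\nab u\|+\sqrt\nu|\xi|\|p\|_{L^\infty}+\nu^{1/4}\|F\|.\label{eq:w}
\end{align}
\end{lemma}

\begin{proof}
The formula for $u_h$ is the horizontal part of the equation. Incompressibility reads $\eps w'=-i|\xi|u_\parallel$, so the vertical part is $p'=F_3-\nu|\xi|^2w-i\nu|\xi|\eps u_\parallel'$. This bounds $p'$. Testing the $\parallel$ component against a fixed bump function bounds an average of $p$, and \eqref{eq:p} follows.

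The $\perp$ component is $u_\parallel=\eps F_\perp+\nu\eps\Delta_\eps u_\perp$. Therefore
\[
\frac w{|\xi|}=-i\int_0^z\big(F_\perp-\nu|\xi|^2u_\perp\big)-i\nu\eps^2\big(u_\perp'(z)-u_\perp'(0)\big).
\]
By \eqref{eq:R}, $\|u_h'\|_{L^\infty}\lesssim d^{-1}|\xi|\|p\|_{L^\infty}+\eps d^{-3/2}\|F\|$, which gives \eqref{eq:w}.
\end{proof}

Since $\|w_i\|_{L^\infty}^2\le\lambda_i\le2$, we have $\|(G_i^0)'\|\le2/c_0$. Let $\cA'$ be the subset of $\cA$ on which $\|G_i'\|\le1+2/c_0$. It is convex and compact, and it is nonempty by Theorem \ref{thm:mean}(i). For a mean field coming from $\cA'$, consider on the mode $\xi$ the system
\begin{equation}\label{eq:mode}
\begin{gathered}
\eps^{-1}(e_3\times u+\nab p)-\nu\Delta_\eps u=j\times\Bb+\theta e_3+f,\qquad\nab\cdot u=0,\\
j=\cP(u\times\Bb+g),\qquad-\Delta_\eps\theta=(1-\Pi_\xi)w+h,
\end{gathered}
\end{equation}
with Dirichlet conditions on $u,\theta$ and the parities of symmetric fields. Set
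\[
\cN^2=|\xi|^{-2}\|u\|^2+\nu\|\nab u\|^2+\|j\|^2+\|\nab\theta\|^2 .
\]

\begin{lemma}\label{lem:limit}
Consider a sequence of solutions of \eqref{eq:mode} with $\cN$ bounded. Suppose that $\eps\to0$ and $\sqrt\nu|\xi|\to0$, and that $f\to0$, $g/|\xi|\to0$ and $h/|\xi|\to h_0$ in $L^2$. Along a subsequence, the element of $\cA'$ converges, $e$ converges, $|\xi|^{-1}\to\kappa\in[0,1]$ and $j$ converges weakly. Moreover $u/|\xi|\to\phi$ and $|\xi|\theta\to\vartheta=(1-\Pi_\xi)\phi_3+h_0$ strongly in $L^2$. With $\beta=e\cdot\Bb$, the limits satisfy $\phi_\parallel=j_\parallel=0$, $\phi_3(0)=0$ and
\begin{equation}\label{eq:limit}
\phi_3'=-i\beta j_3,\qquad\phi_\perp'=i(\kappa\vartheta-\beta j_\perp),\qquad\kappa j_\perp=\beta\phi_3,\qquad\kappa j_3=-\beta\phi_\perp .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:Ekman} with $F=j\times\Bb+\theta e_3+f$, which is bounded in $L^2$. Along a subsequence $F$ converges weakly, and $p$ converges uniformly by \eqref{eq:p}. Then $u_h/|\xi|\to ipe^\perp$ in $L^2$, and $w/|\xi|\to-i\int_0^zF_\perp$ uniformly by \eqref{eq:w}. In the limit $p'=F_3$.

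The convergence of $|\xi|\theta$ follows from $(1-\varkappa^2\partial_z^2)|\xi|\theta=((1-\Pi_\xi)w+h)/|\xi|$. Since $j_\parallel=i\varkappa j_3'\rightharpoonup0$, the limit force has $F_\perp=\beta j_3$ and $F_3=\kappa\vartheta-\beta j_\perp$. This gives the first two equations in \eqref{eq:limit}. The last two are the limit of Ohm's law divided by $|\xi|$.
\end{proof}

\begin{proposition}\label{prop:coercive}
There is $C>0$ such that, for all small $\eps,\nu$, all elements of $\cA'$ and all $\xi\ne0$, the solutions of \eqref{eq:mode} satisfy
\[
C^{-1}\cN^2\le\nu\|\nab u\|^2+\|j\|^2-\Re\langle\theta,w\rangle+C\big(\|f\|^2+|\xi|^{-2}\|g\|^2+|\xi|^{-2}\|h\|^2\big).
\]
\end{proposition}

\begin{proof}
Suppose not. Since $|\langle\theta,w\rangle|\le\cN^2$, there is a sequence with $\eps,\nu\to0$ and $\cN=1$, along which $f$, $g/|\xi|$ and $h/|\xi|$ tend to zero and
\begin{equation}\label{eq:contra}
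\nu\|\nab u\|^2+\|j\|^2\le\Re\langle\theta,w\rangle+o(1).
\end{equation}
If $u/|\xi|\to0$ along a subsequence, then $\nab\theta\to0$ by the heat equation, and \eqref{eq:contra} gives the contradiction $\cN\to0$. As $\|u\|/|\xi|\le\nu^{-1/2}|\xi|^{-2}$, this happens unless $\sqrt\nu|\xi|\to0$. We may therefore apply Lemma \ref{lem:limit}, and it remains to prove that $\phi=0$.

In the limit, \eqref{eq:contra} gives $\|j\|\le\|(1-\Pi_\xi)\phi_3\|$. If $\kappa>0$, then $\xi$ is eventually constant and $\|j\|^2=\|j_3\|^2+\|(\xi\cdot\Bb)\phi_3\|^2$. By parity and Theorem \ref{thm:mean}(ii), $\phi_3=0$. If $\kappa=0$, then $\beta\phi_3=0$, so the first equation in \eqref{eq:limit} gives $(|\phi_3|^2)'=0$, and again $\phi_3=0$.

In both cases $j=0$ and $\vartheta=0$. Thus $\phi_\perp$ is constant and $\beta\phi_\perp=0$. By Theorem \ref{thm:mean}(iii), $\phi_\perp=0$.
\end{proof}

\subsection{The problem with frozen magnetic field}
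Let $\Lambda$ be the multiplier $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and define
\[
\|v\|_r=\|\Lambda^rv\|_{L^2(\cD)},\qquad\|v\|_*=\sum_\xi\langle\xi\rangle\|v_\xi\|_{L^\infty(0,2L)} .
\]
Young's inequality in $\xi$ gives $\|vv'\|_*\lesssim\|v\|_*\|v'\|_*$ and, for $r\ge0$,
\begin{equation}\label{eq:tame}
\|vv'\|_r\lesssim\|v\|_*\|v'\|_r+\|v\|_r\|v'\|_*,\qquad\|[\Lambda^6,v]v'\|_r\lesssim\|v\|_*\|v'\|_{r+5}+\|v\|_{r+6}\|v'\|_* .
\end{equation}
Let $\cB_K$ be the set of symmetric triples $(u,b,\theta)$ on $\cD$ with zero horizontal average, with $\nab\cdot u=0$, with $u$ and $\theta$ vanishing on $\partial\cD$, and with
\[
\|u\|_5+\sqrt\nu\|\nab u\|_6+\|\nab b\|_6+\|\nab\theta\|_6+\|u\|_*+\|b\|_*+\|\nab\theta\|_*\le K .
\]
For fixed $\eps,\nu>0$, this set is convex and compact in $L^2(\cD)$.

Fix a compact interval $J\subset(0,\infty)$ whose interior contains the values of $\lambda_i(a_{3-i}L/|m_i|)^{1/2}$ on $\cA'$, for $i=1,2$. Let $W_1=w_1\cos x$ and $W_2=w_2\cos y$, and let $\Pi$ be the orthogonal projection onto their span. Given a point
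\[
\big((a_i,G_i)_{i=1,2},\ (A_1,A_2),\ (u^\flat,b^\flat,\theta^\flat)\big)\in\cK:=\cA'\times J^2\times\cB_K,
\]
we set $B^\flat=\Bb+\delta b^\flat$ and consider the linear problem
\begin{equation}\label{eq:frozen}
\begin{gathered}
\eps^{-1}(e_3\times u+\nab p)-\nu\Delta_\eps u=j\times B^\flat+\theta e_3+f(u^\flat),\qquad\nab\cdot u=0,\\
j=\cP(u\times B^\flat),\qquad-\Delta_\eps\theta=(1-\Pi)w+A_1W_1+A_2W_2+h(u^\flat,\theta^\flat),
\end{gathered}
\end{equation}
with Dirichlet conditions on $u$ and $\theta$. We then define $b$ by \eqref{eq:BS}.

\begin{proposition}\label{prop:frozen}
There is $K\ge1$ such that, for small $\omega$, problem \eqref{eq:frozen} defines a continuous map $\cK\to\cB_K$ with value $(u,b,\theta)$. As $\omega\to0$, uniformly on $\cK$,
\begin{equation}\label{eq:conv}
\|u-u^0\|+\|b-\Bb\cdot\nabla u^0\|\to0,
\end{equation}
where
\[
u^0=\frac{A_1}{\lambda_1}(0,\zeta_1\sin x,w_1\cos x)+\frac{A_2}{\lambda_2}(-\zeta_2\sin y,0,w_2\cos y).
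\]
\end{proposition}

\begin{proof}
Implicit constants are independent of $K$, and $\omega$ is small depending on $K$. For a solution of \eqref{eq:frozen} put
\[
N=\|u\|_5+\sqrt\nu\|\nab u\|_6+\|j\|_6+\|\nab\theta\|_6,\qquad N_*=\|u\|_*+\|j\|_*+\|\nab\theta\|_* .
\]

\medskip
\emph{Step 1: the data.} Write $f^\flat=f(u^\flat)$ and $h^\flat=h(u^\flat,\theta^\flat)$. By \eqref{eq:tame}, $\|h^\flat\|_5+\|h^\flat\|_*\lesssim K^3\omega$. Interpolation gives $\|u^\flat\|_6\lesssim K\nu^{-1/4}$, and hence
\[
\|\Lambda^6u^\flat\|_{L^\infty_zL^2_{x,y}}\lesssim\|u^\flat\|_6^{1/2}\|\partial_zu^\flat\|_6^{1/2}\lesssim K\delta^{-1}\nu^{-3/8}.
\]
We deduce that
\begin{equation}\label{eq:inertia}
\|f^\flat\|_6\lesssim K^2\omega,\qquad|\langle\Lambda^6f^\flat,\Lambda^6u\rangle|\lesssim K^2\omega N,\qquad\nu^{-1/4}\sum_\xi\langle\xi\rangle\|f^\flat_\xi\|\lesssim K^2\omega .
\end{equation}
The first bound uses that $H^6(\TT^2)$ is an algebra. For the second we integrate by parts and use $\|u^\flat\otimes u^\flat\|_6\lesssim K^2\nu^{-1/4}$. The third follows from $\|u^\flat\|_*\|\nab u^\flat\|_6\le K^2\nu^{-1/2}$.

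\medskip
\emph{Step 2: the energy estimate.} Apply $\Lambda^6$ to the momentum equation and to Ohm's law, and test with $\Lambda^6u$ and $\Lambda^6j$. The terms $(\Lambda^6j\times B^\flat)\cdot\Lambda^6u$ and $(\Lambda^6u\times B^\flat)\cdot\Lambda^6j$ cancel, and $\Lambda$ commutes with $\Bb$. Therefore
\begin{align*}
\nu\|\nab u\|_6^2+\|j\|_6^2-\langle\Lambda^6\theta,\Lambda^6w\rangle
&\le\langle\Lambda^6f^\flat,\Lambda^6u\rangle+\delta\|[\Lambda^6,b^\flat\times]j\|_1\|u\|_5+\delta\|[\Lambda^6,b^\flat\times]u\|\,\|j\|_6\\
&\lesssim K^2\omega(1+N+N_*)N,
\end{align*}
by \eqref{eq:tame} and $\|b^\flat\|_7\lesssim K$. Only five derivatives of $u$ enter the commutators.

Each nonzero mode solves \eqref{eq:mode} with $f=\delta j\times b^\flat+f^\flat$, $g=\delta u\times b^\flat$ and $h=\sum A_iW_i+h^\flat$. We have $\|f\|_6+\|g\|_5\lesssim K^2\omega(1+N+N_*)$ and $\|h\|_5\lesssim1$. Summing Proposition \ref{prop:coercive} with the weights $\langle\xi\rangle^{12}$, and adding $\|\overline j\|^2$, gives
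\begin{equation}\label{eq:N}
N\lesssim1+K^2\omega(N+N_*).
\end{equation}

\medskip
\emph{Step 3: pointwise bounds in $z$.} The total force $F=j\times B^\flat+\theta e_3+f^\flat$ satisfies $\|F\|_6\lesssim1+N+K\omega N_*$. By \eqref{eq:R},
\[
\|u_{h,\xi}\|_{L^\infty}\lesssim|\xi|\|p_\xi\|_{L^\infty}+\eps\|(j\times B^\flat)_\xi\|_{L^\infty}+\nu^{-1/4}\|f_\xi^\flat\| .
\]
By \eqref{eq:p} and \eqref{eq:w}, both $|\xi|\|p_\xi\|_{L^\infty}$ and $\|w_\xi\|_{L^\infty}$ are bounded by $C|\xi|^3(\cN_\xi+\|F_\xi\|)$, where $\cN_\xi$ is the value of $\cN$ on the mode $\xi$. We multiply by $\langle\xi\rangle$ and sum, using the Cauchy--Schwarz inequality and \eqref{eq:inertia}. This gives $\|u\|_*\lesssim1+N+K\omega N_*$.

The $L^\infty$ bounds on $\cP$ and $\nab\Delta_\eps^{-1}$ give $\|j\|_*+\|\nab\theta\|_*\lesssim1+\|u\|_*$. Together with \eqref{eq:N}, we find $N+N_*\lesssim1$. Since $\|\nab b\|_6\lesssim\|j\|_6$ and $\|b\|_*\lesssim\|j\|_*$, we can fix $K$ so that $(u,b,\theta)\in\cB_K$.

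\medskip
\emph{Step 4: existence and continuity.} Fix $\eps,\nu$ and eliminate $j$. Consider the space of symmetric pairs $(u,\theta)$ with zero horizontal average, $\nab\cdot u=0$ and $\Lambda^6u,\Lambda^6\theta\in H^1_0(\cD)$. On this space $N$ and $N_*$ are finite, and \eqref{eq:frozen} is a compact perturbation of the Stokes and Laplace problems. Steps 2 and 3 show that the homogeneous problem has only the zero solution. Hence \eqref{eq:frozen} is uniquely solvable.

If the data converge in $\cK$, the uniform bounds allow us to pass to the limit in \eqref{eq:frozen} along a subsequence. Uniqueness and the compactness of $\cB_K$ then give continuity.

\medskip
\emph{Step 5: convergence.} By the uniform bounds, it is enough to prove \eqref{eq:conv} for each fixed $\xi$ and along subsequences. Lemma \ref{lem:limit} applies with $\kappa=|\xi|^{-1}$ and $h_0=\sum A_i(W_i)_\xi$.

System \eqref{eq:limit} has at most one solution with the required parity. Indeed, when $h_0=0$ we have $(i\phi_\perp\phi_3^*)'=|j|^2-\vartheta\phi_3^*$, where $*$ denotes complex conjugation. Integrating gives $\|j\|=\|(1-\Pi_\xi)\phi_3\|$, and we conclude as in Proposition \ref{prop:coercive}.

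By \eqref{eq:ode}, with $\zeta=i\phi_\perp$, the solution is $\phi=u^0_\xi$. Thus $u_\xi\to u^0_\xi$ strongly. The strong convergence of $\cP$ and of \eqref{eq:BS} then gives $b_\xi\to i|\xi|^{-2}(\xi\cdot\Bb)u^0_\xi$, as required.
\end{proof}

\section{Construction of the dynamo and proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The fixed point}
Given a point of $\cK$, let $(u,b,\theta)$ be as in Proposition \ref{prop:frozen}, and let $\cE=\overline{u\times b}$ be the mean electromotive force. Define $\widetilde A_i$, $\cF_i$ and $M_i$ by
\[
\Pi w=\widetilde A_1W_1+\widetilde A_2W_2,\qquad\cF_1(t)=\cE_1(L-t),\qquad\cF_2(t)=-\cE_2(t),\qquad M_i=\int_0^L\cF_i .
\]
A direct computation gives the alpha-effect of the two families of rolls:
\[
\overline{u^0\times(\Bb\cdot\nabla u^0)}=-\Big(\frac{A_1^2}{\lambda_1^2}w_1\zeta_1X,\ \frac{A_2^2}{\lambda_2^2}w_2\zeta_2Y,\ 0\Big).
\]
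Since $u$ and $b$ are uniformly bounded, \eqref{eq:conv} shows that, as $\omega\to0$ and uniformly on $\cK$,
\begin{equation}\label{eq:out}
\widetilde A_i=\frac{A_i}{\lambda_i}+o(1),\qquad\cF_i=(-1)^i\frac{A_i^2}{\lambda_i^2}g_i+o(1)\ \text{ in }L^2(0,L),\qquad M_i=\frac{A_i^2}{\lambda_i^2}|m_i|+o(1).
\end{equation}
The signs in Theorem \ref{thm:mean}(i) are used here: they make both $M_1$ and $M_2$ positive. We may therefore define
\[
a_i^\sharp=a_i\Big(\frac{\widetilde A_i}{A_i}\Big)^{3/2},\qquad G_i^\sharp(t)=\frac1{M_i}\int_0^t\cF_i,\qquad A_i^\sharp=A_i\Big(\frac{a_{3-i}L}{M_i}\Big)^{1/2}.
\]

\begin{proposition}\label{prop:fixed}
For small $\omega$, the map sending a point of $\cK$ to $\big((a_i^\sharp,G_i^\sharp)_{i=1,2},(A_1^\sharp,A_2^\sharp),(u,b,\theta)\big)$ has a fixed point.
\end{proposition}

\begin{proof}
By \eqref{eq:out},
\[
a_i^\sharp=a_i\lambda_i^{-3/2}+o(1),\qquad G_i^\sharp=G_i^0+o(1)\ \text{ in }H^1(0,L),\qquad A_i^\sharp=\lambda_i\Big(\frac{a_{3-i}L}{|m_i|}\Big)^{1/2}+o(1).
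\]
Also $G_i^\sharp(0)=0$ and $G_i^\sharp(L)=1$. By Theorem \ref{thm:mean}(i), the definitions of $\cA'$ and $J$, and Proposition \ref{prop:frozen}, the map sends the compact convex set $\cK$ continuously into itself. Schauder's theorem applies.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C_0$ so large that Proposition \ref{prop:fixed} applies, and consider a fixed point. From $a_i^\sharp=a_i$ we get $\Pi w=A_1W_1+A_2W_2$. Hence \eqref{eq:frozen} coincides with \eqref{eq:mom}--\eqref{eq:ohm} for $B=\Bb+\delta b$.

From $G_i^\sharp=G_i$ and $A_i^\sharp=A_i$ we get $\cF_i=a_{3-i}LG_i'$. Differentiating \eqref{eq:XY}, this means that
\[
X'=a_1+\cE_2,\qquad Y'=a_2-\cE_1
\]
on $(0,L)$, and by symmetry on $(0,2L)$. As $\Bb$ vanishes on both plates, we have $e_3\times\Bb'=\cP\cE$. On the other hand $\overline j=\delta\cP\cE$, so that $\nab\times\Bb=\delta\overline j$. We extend $\Bb$ by zero and $b$ by \eqref{eq:BS}. Then \eqref{eq:amp} holds and $B$ decays at infinity.

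We have found a bounded steady $H^1$ solution of \eqref{CDE}--\eqref{eq:BC}, which is smooth by elliptic regularity. The rescaled fields $u$ and $B$ are bounded in $L^\infty$ by an absolute constant. They are bounded below in $L^2$ by \eqref{eq:conv} and \eqref{eq:XY}. Their units are $k\delta=(kL)^{1/2}$ and $\delta=(L/k)^{1/2}$, and $kL$ is comparable to $E\,\Ra$. This gives \eqref{eq:sizes}, after increasing $C_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Taylor}]
Take $\Pm=1$ and $\Ra=R/E$, and let $E\to0$. Then $\eps$ is fixed and $\nu\to0$. The fields $u$, $B$ and $\nabla\times B$ are bounded in $L^\infty$, and $B$ and $\Theta$ are bounded in $H^1$. Along a subsequence, $u$ and $\nabla\times B$ converge weakly, while $B$ and $\Theta$ converge strongly in $L^2$.

The viscous and inertial terms tend to zero in the sense of distributions. All the other terms pass to the limit, as do the stated boundary conditions and the lower bound on $\|B\|$. The vertical component of the curl of the limiting momentum equation is $-\partial_zu_3=e_3\cdot\nabla\times((\nabla\times B)\times B)$. Integrating it in $z$ gives Taylor's constraint.
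\end{proof}

\appendix
\section{Spectral stability of the state of rest}\label{appendix}
The scaling $E^{-4/3}$ of the linear threshold is classical \cite{Ch61}. For completeness we prove the lower bound for rigid plates, including oscillatory modes.

\begin{lemma}
There is $c>0$, depending only on $\Pm/q$, such that for $E\le1$ and $0\le\Ra\le cE^{-4/3}$ the linearization of \eqref{CDE}--\eqref{eq:BC} at zero has no eigenvalue with nonnegative real part.
\end{lemma}

\begin{proof}
The magnetic field decouples and decays, and so do the horizontal averages. Let $P=\Pm/q$ and $\theta=q\Theta$. An eigenfunction with horizontal wavenumber $k>0$ and eigenvalue $\Pm\,\lambda$ solves
\[
\lambda u+E^{-1}(e_3\times u+\nabla p)=\Delta u+\Ra\,\theta e_3,\qquad P\lambda\theta=w+\Delta\theta .
\]
Suppose that $\Re\lambda\ge0$, and put $m=k^2+|\lambda|$. Let $w_n$ be the coefficients of $w$ in the Dirichlet eigenbasis of $-\Delta$, with eigenvalues $\mu_n\ge k^2$. The energy identity gives
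\[
D:=\Re\lambda\|u\|^2+\|\nabla u\|^2=\Ra\sum_n\frac{\mu_n+P\Re\lambda}{|\mu_n+P\lambda|^2}|w_n|^2\lesssim\Ra\min\Big\{\frac D{m^2},\frac{\|w\|^2}m\Big\}.
\]
In particular $m\lesssim\Ra^{1/2}$.

The vertical vorticity $\zeta$ satisfies $(w+E\zeta')'=E(\lambda+k^2)\zeta$. At the plates $w=w'=0$, and $\|w''\|+\|\zeta'\|\lesssim k\|\nabla u\|$. Hence the average of $w+E\zeta'$ over a layer of thickness $\sqrt E$ next to a plate is $O(E^{3/4}k\|\nabla u\|)$. It follows that $\|w\|\lesssim(Em+E^{3/4}m^{1/2})\|\nabla u\|$. Combining the estimates, $1\lesssim\Ra^{3/2}E^2+\Ra\,E^{3/2}$, which forces $\Ra\gtrsim E^{-4/3}$.
\end{proof}

\end{document}
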